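\documentclass[aps,prd,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{The minimal number of BPS preons in eleven-dimensional supergravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An M-theory state preserving $k$ supersymmetries may be viewed as a composite
of $n=32-k$ BPS preons. We prove that no solution of $D$=11 supergravity has
$1\leq n\leq 5$: a solution with at least $27$ Killing spinors has all $32$.
No restriction is placed on the form of the metric or the flux. Only $n=1,2$
had been excluded in this generality. Since $n=6$ is realized by Michelson's
plane wave, the bound is sharp and solves the $D$=11 supersymmetry gap problem.
The proof uses Penrose limits to reduce the problem to plane waves, which are
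then treated by means of the Hopf map $S^{15}\to S^8$.
\end{abstract}

\maketitle

1. {\it Introduction}. In the M-algebra $\{Q_\alpha,Q_\beta\}=Z_{\alpha\beta}$,
the charges of a state preserving $k$ supersymmetries can be written as
\begin{equation}
 z_{\alpha\beta}=\sum_{i=1}^{n}\lambda^i_\alpha\lambda^i_\beta\ ,\qquad n=32-k\ ,
\end{equation}
with $n$ independent bosonic spinors $\lambda^i$. This led Bandos, de
Azc\'arraga, Izquierdo and Lukierski \cite{BAIL} to regard such a state as made
of $n$ {\it BPS preons}. The algebra allows every $n$, but they conjectured that
ordinary $D$=11 spacetime only accommodates composites with $n\geq16$. For a
solution of $D$=11 supergravity \cite{CJS}, $k$ is the number of Killing spinors
and the preonic spinors span their annihilator \cite{BAIPV}. Plane waves with
$k>16$ \cite{CLP,GH} soon showed that $n$ can be smaller than $16$, and
Michelson \cite{Mi} found one with $n=6$. Finding the smallest nonzero value of
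$n$ \cite{BA} is also known as the supersymmetry gap problem \cite{DGS}.

The value $n=1$ was excluded in \cite{GGPR,FG}, and $n=2$ by Gran, Gutowski and
Papadopoulos \cite{GGP} with computer assistance. The local proofs go through
the Lorentz orbits of the $n$-plane of preonic spinors, and have not been
extended to $n=3$. For $n=3,4,5$ there are partial results. Michelson's computer
analysis \cite{Mi} found no solution with $k=28$ or $30$ among the plane waves
with constant flux in a four- or a seven-parameter family. A further class of
waves was treated in \cite{GGP}. Recently Di Bella, de Graaf and Santi
\cite{DGS} proved that $k>26$ implies local maximal supersymmetry when the
four-form has rank at most six and Euclidean support.

In this paper we settle the general case. We consider smooth bosonic solutions
$(M,g,F)$ of $D$=11 supergravity, with $M$ connected, oriented, time-oriented
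and spin, and prove that
\begin{equation}\label{main}
 k\geq 27\quad\Longrightarrow\quad k=32\ .
\end{equation}
Thus, {\it the smallest nonzero number of BPS preons in a solution of $D$=11
supergravity is exactly six}. The proof does not use the earlier results for
$n=1,2$. In Sec.~2 we reduce the local problem to plane waves with arbitrary,
time-dependent profiles. These are treated in Secs.~3 and 4. In Sec.~5 we
exclude quotients and check that $n=6$ occurs. The study of highly
supersymmetric solutions through their plane wave limits was suggested in
\cite{FMP2}. The rotations generated by pairs of Killing spinors, which we use
in Sec.~4, are also the main tool of \cite{FS,Sa,DGS}.

\medskip
2. {\it Reduction to plane waves}. We use the mostly plus signature and real
gamma matrices, and we denote vectors and forms and their Clifford images by the
same letter, so that $X^2=g(X,X)$. The invariant symplectic form on spinors
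obeys $(X\epsilon,\epsilon')=-(\epsilon,X\epsilon')$, and the current $\xi$ of
$\epsilon$ is defined by $g(\xi,X)=(\epsilon,X\epsilon)$. If $a\neq0$ is null,
$S_a=\ker a$ is a $16$-dimensional Lagrangian subspace, and the current of a
nonzero spinor in $S_a$ is a nonzero multiple of $a$. Killing spinors are those
parallel for
\begin{equation}\label{D}
 {\cal D}_X=\nabla_X+\tfrac1{24}(XF-3FX)\ .
\end{equation}
We shall need two known facts. First, on a solution the curvature ${\cal R}$ of
${\cal D}$ satisfies \cite{GP,BAPV}
\begin{equation}\label{gtr}
 \Gamma^\nu{\cal R}_{\mu\nu}=0\ .
\end{equation}
Secondly, the current of a Killing spinor is a Killing vector that preserves
$F$, and the spinorial Lie derivative along it maps Killing spinors to Killing
spinors \cite{GP,FMP1}.

We show now that $n\leq5$ implies ${\cal R}=0$ for every solution, provided
that it does so for plane waves. Fix a point $o$ and a null vector $a$ at $o$.
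There are coordinates $(u,y^-,y^i)$, $i=1,\dots,9$, centred at $o$, in which
$a=\partial_u$ and \cite{Pe,Gu}
\begin{equation}
 g=2E^uE^-+E^iE^i\ ,\qquad E^u=du+B_-dy^-+B_idy^i\ ,\quad E^-=dy^-\ ,\quad
 E^i=C^i{}_jdy^j\ .
\end{equation}
Let $(a,\ell,e_i)$ be the dual frame and
$\phi_\mu(u,y^-,y^i)=(u,\mu^2y^-,\mu y^i)$. As $\mu\to0$, the fields
$g_\mu=\mu^{-2}\phi_\mu^*g$, $F_\mu=\mu^{-3}\phi_\mu^*F$ and the coframe
$\phi_\mu^*(E^u,\mu^{-2}E^-,\mu^{-1}E^i)$ converge smoothly near $o$. The limit
is the Penrose--G\"uven plane wave \cite{Pe,Gu}, which a change of coordinates
brings to the form (\ref{wave}) below. It has at least $k$ Killing spinors
\cite{Ge,BFP}. Indeed, the $k$-planes of values at $o$ of the Killing spinors
converge along a subsequence, and the limiting plane is fixed pointwise by
parallel transport around every loop. If $n\leq5$, the limit therefore has
vanishing supercurvature by our proviso.

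Some components of ${\cal R}$ survive the limit unchanged. The connection
(\ref{D}) is invariant under $(g,F)\to(\mu^{-2}g,\mu^{-3}F)$. The map $\phi_\mu$
takes the frame of $g_\mu$ to
$(a,\mu^2\ell,\mu e_i)=\mu(\mu^{-1}a,\mu\ell,e_i)$, and the boost in parentheses
acts on $S_a$ as $\mu^{-1/2}$. Hence, for $s,t\in S_a$, the frame component
$(s,{\cal R}(a,e_i)t)$ at $o$ is multiplied by
$\mu^{-1/2}\mu\,\mu^{-1/2}=1$. It vanishes in the limit, so it vanishes on $M$.
Since $S_a$ is Lagrangian, this means that
\begin{equation}\label{aR}
 a\,{\cal R}(a,b)\,t=0\qquad\text{for all null $a$ and all }b\perp a\ ,
\end{equation}
whenever $t\in S_a$.

Eq.~(\ref{aR}) also holds when $t$ is the value of a Killing spinor. These
values and $S_a$ together span all spinors, unless $S_a$ contains a nonzero
spinor $\lambda$ orthogonal to all Killing spinors. In that case $a$ is
proportional to the current of $\lambda$. The rays of such preonic spinors form
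a projective space of dimension $n-1\leq4$, so the exceptional directions $a$
have measure zero in the celestial sphere $S^9$. By continuity, (\ref{aR}) holds
for all $a$ and {\it all} spinors $t$.

For fixed $t$, the spinor-valued two-form $\psi={\cal R}t$ is gamma-traceless by
(\ref{gtr}). After complexification such forms make up the irreducible
$1408$-dimensional representation of $Spin(1,10)$. Those obeying
$a\psi(a,b)=0$ for all null $a$ and $b\perp a$ form an invariant subspace. This
subspace is proper: if $z=e_1+ie_2$ and $\chi\neq0$ satisfies
$\ell\chi=z\chi=0$, then $\psi=(\ell\wedge z)\otimes\chi$ is gamma-traceless and
$a\psi(a,e_1)=a\chi\neq0$. The subspace is therefore zero, and ${\cal R}=0$.

\medskip
3. {\it Plane waves and $Spin(9)$ spinors}. The general plane wave is
\begin{equation}\label{wave}
 g=2\,du\,dx^--A_{ij}(u)x^ix^jdu^2+dx^idx^i\ ,\qquad F=-12\,du\wedge\theta(u)\ ,
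\end{equation}
where $A$ is symmetric and $\theta$ is a three-form on $\R^9$. We first write
its Killing spinor equations ({\it cf.} \cite{CLP,GH,BMO}) in our normalization.
Take the frame $a=\partial_u+\frac12A(x,x)\partial_-$, $\ell=\partial_-$,
$e_i=\partial_i$. The only nontrivial component of the spin connection is in
$\nabla_u=\partial_u+\frac12(Ax)\ell$. The space $S=S_a\cong\R^{16}$ carries the
scalar product $\ip{s}{t}=(s,\ell t)$, which we may take positive, and the $e_i$
act on it as symmetric $Spin(9)$ gamma matrices $\gamma_i$. Two-forms and
three-forms act as antisymmetric matrices. Put $\epsilon=\chi+\frac12\ell\eta$
with $\chi,\eta\in S$, and $\Omega_b=3\theta b+b\theta$ for $b\in\R^9$. Then
${\cal D}\epsilon=0$ reads
\begin{equation}
 \partial_-\epsilon=0\ ,\quad \partial_b\chi=0\ ,\quad
 \partial_b\eta=-\Omega_b\chi\ ,\quad \chi'=\theta\chi\ ,\quad
 \eta'+3\theta\eta=(Ax)\chi\ ,
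\end{equation}
where the prime is $\partial_u$. Thus $\eta=\eta_0(u)-\Omega_x\chi(u)$ with
$\eta_0'=-3\theta\eta_0$, and $\chi$ must be annihilated by all the matrices
\begin{equation}\label{U}
 U_b=(Ab)+9\theta^2b+6\theta b\theta+b\theta^2+3\theta'b+b\theta'\ .
\end{equation}
The $\eta_0$ give $16$ Killing spinors. The values at $u$ of the allowed $\chi$
form a subspace $K\subset S$ with
\begin{equation}\label{UK}
 U_bK=0\ ,\qquad \dim K=16-n\ .
\end{equation}
For a $p$-form $Z$ one has $\gamma_iZ\gamma_i=(-1)^p(9-2p)Z$, and $\theta^2$ is
a scalar plus a four-form. This gives
$\gamma_iU_{e_i}=\tr A+\frac92\tr\theta^2$. Hence $K\neq0$ implies
\begin{equation}\label{ein}
 \tr A=-\tfrac92\tr\theta^2\ ,
\end{equation}
which is the only nontrivial field equation for (\ref{wave}).

For $s,t\in S$ define
\begin{equation}\label{f}
 M_{ij}(s,t)=\tfrac12\ip{\gamma_is}{\Omega_{e_j}t}
            +\tfrac12\ip{\gamma_it}{\Omega_{e_j}s}\ ,\quad
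 f(s,t)=\tfrac14M_{ij}(s,t)\gamma_i\gamma_j\ ,\quad
 \tilde f(s,t)=f(s,t)-\ip{s}{t}\theta\ .
\end{equation}
Since $\ip{bs}{\Omega_bs}=0$, the matrix $M$ is antisymmetric, and $f$ is the
two-form with $[f,b]=Mb$. The current of the Killing spinor with $\eta_0=0$ is
$\xi=|\chi|^2\partial_u+M_{ij}(\chi,\chi)x^j\partial_i+q\,\partial_-$, where
$|\chi|$ is constant and $q$ is quadratic in $x$. The equation
${\cal L}_\xi F=0$ is $|\chi|^2\theta'=[f(\chi,\chi),\theta]$. At $x=0$ we have
$[\xi,a]=[\xi,\ell]=0$ and $[\xi,e_i]=-Me_i$, so that the spinorial Lie
derivative there is $|\chi|^2\partial_u-f(\chi,\chi)$. It acts on $K$ as
$-\tilde f(\chi,\chi)$. Polarizing, we obtain
\begin{equation}\label{sym}
 [f(s,t),\theta]=\ip{s}{t}\,\theta'\ ,\qquad \tilde f(s,t)K\subset K
 \qquad (s,t\in K)\ .
\end{equation}

From now on $n\leq5$. We shall use three properties of $Spin(9)$ spinors.

i) Let $H(s,t)=\ip{s}{\gamma_it}e_i$. A unit vector $v$ splits $S$ into its
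eight-dimensional eigenspaces $S_\pm(v)$, and we write $y=y_++y_-$. A unit
spinor $s$ lies in $S_+(v)$ if and only if $H(s,s)=v$. Every unit spinor lies in
some $S_+(v)$, because $Spin(9)$ is transitive on $S^{15}$; the map
$s\mapsto H(s,s)$ is the Hopf map. The hypothesis $n\leq5$ gives
\begin{equation}\label{three}
 \dim K_\pm(v)\geq8-n\geq3\ ,\qquad K_\pm(v)=K\cap S_\pm(v)\ .
\end{equation}
In particular, $H(K,K)$ spans $\R^9$. Also, the spinors $bs$ with $b\in\R^9$,
$s\in K$ span $S$, since for $y\neq0$ the nine independent spinors $\gamma_iy$
cannot all be orthogonal to $K$. For $s\in S_+(v)$, let
$\sigma_s:S_-(v)\to v^\perp$ be the transpose of $b\mapsto bs$. If $|s|=1$, this
is an isometry between eight-dimensional spaces. Hence, for $s,t\in S_+(v)$,
\begin{equation}\label{tri}
 H(s,y)=\ip{s}{y}v+\sigma_sy_-\ ,\qquad
 \sigma_s^T\sigma_t+\sigma_t^T\sigma_s=2\ip{s}{t}\ ,\qquad
 \sigma_s\sigma_t^T+\sigma_t\sigma_s^T=2\ip{s}{t}\ .
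\end{equation}

ii) A nonzero two-form has a kernel of dimension at most eight in $S$, with
equality only if it is proportional to $\gamma_1\gamma_2+\gamma_3\gamma_4$ in
some orthonormal basis. Indeed, its eigenvalues are
$i(\pm a_1\pm a_2\pm a_3\pm a_4)$ with $a_1\geq\dots\geq a_4\geq0$, and
reversing the first sign makes a zero eigenvalue nonzero. Equality requires
$|a_2\pm a_3\pm a_4|=a_1$ for all signs, {\it i.e.} $a_1=a_2$ and $a_3=a_4=0$.

iii) Given a unit vector $v$, write $\theta=v\omega+\tau$, where
$\omega=\frac12\{\theta,v\}$ and $\tau$ are a two-form and a three-form on
$v^\perp$. The matrix $\omega$ preserves $S_\pm(v)$, and $\tau$ interchanges
them. Let $s\in S_+(v)$ be a unit spinor and define $w\perp v$ by $ws=\tau s$.
Then $\Omega_vs=4\omega s+2ws$, and
$(\Omega_bs)_-=-3[\omega,b]s-2b\omega s$ for $b\perp v$. Inserting this in
(\ref{f}) we find
\begin{equation}\label{fs}
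 f(s,s)=wv-3\omega+\sum_{i<j}\ip{\gamma_i\gamma_js}{\omega s}\,\gamma_i\gamma_j\ ,
\end{equation}
where $i,j$ label an orthonormal basis of $v^\perp$. On $S_+(v)$ these $28$
matrices $\gamma_i\gamma_j$ are an orthogonal basis of the antisymmetric
matrices, with squared norm $8$. The sum in (\ref{fs}) therefore acts on
$S_+(v)$ as $4\,\omega s\wedge s$, where $y\wedge s=ys^T-sy^T$. It follows that
$f(s,s)s=\tau s+\omega s=\theta s$. Thus $\tilde f(s,s)s=0$ for all $s\in S$,
or equivalently
\begin{equation}\label{cyc}
 \tilde f(s,t)y+\tilde f(t,y)s+\tilde f(y,s)t=0\ .
\end{equation}
It also follows that, for orthogonal $t,y\in S_+(v)$, the $S_+\to S_+$ block of
$f(t,y)$ is
\begin{equation}\label{block}
 f(t,y)_{++}=2(\omega t\wedge y+\omega y\wedge t)\ .
\end{equation}

\medskip
4. {\it Plane waves with fewer than six preons}. We fix $u$ and show that, for
$n\leq5$, eqs.~(\ref{UK}) and (\ref{sym}) force all the $U_b$ to vanish. As $u$
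is arbitrary, the wave then has $32$ Killing spinors. The argument has four
steps.

\smallskip
{\it Step 1: the matrix $X=\theta'-2\theta^2$ acts on $K$ as a scalar}. From
(\ref{U}), $U_b-U_b^T=4(bX-X^Tb)$. Hence (\ref{UK}) gives
\begin{equation}\label{HX}
 H(s,Xt)=H(Xs,t)\qquad(s,t\in K)\ .
\end{equation}
Let $s_1\in K$ be a unit spinor and $v=H(s_1,s_1)$. By (\ref{three}) we can
complete $s_1$ to an orthonormal triple $s_1,s_2,s_3$ in $K_+(v)$. Put
$\sigma_i=\sigma_{s_i}$ and $y_i=(Xs_i)_-$. Eq.~(\ref{HX}) gives
$\sigma_iy_j=\sigma_jy_i$, so that $y_2=\sigma_1^T\sigma_2y_1$,
$y_3=\sigma_1^T\sigma_3y_1$ and
\begin{equation}
 \sigma_2\sigma_1^T\sigma_3\,y_1=\sigma_3\sigma_1^T\sigma_2\,y_1\ .
\end{equation}
By (\ref{tri}) the two invertible matrices in this equation are opposite, so
$y_1=0$. Thus $Xs_1\in S_+(v)$, and we obtain the polynomial identity
\begin{equation}
 |s|^2H(s,Xs)=\ip{s}{Xs}\,H(s,s)\qquad(s\in K)\ .
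\end{equation}
The polynomial $|s|^2$ is irreducible. It does not divide $\ip{s}{\gamma_1s}$,
which takes both signs on $K$. Therefore $\ip{s}{Xs}=c|s|^2$ for a constant $c$,
and $H(s,(X-c)s)=0$. Polarizing and using (\ref{HX}) we get $H(s,(X-c)t)=0$ for
all $s,t\in K$, whence $(X-c)t=0$ by i). Since $\ip{s}{Xs}=2|\theta s|^2$, we
may write $c=2m^2$ with $m\geq0$:
\begin{equation}\label{m}
 \theta's=2(\theta^2+m^2)s\ ,\qquad |\theta s|=m|s|\ ,\qquad
 \ip{s}{\theta't}=0\qquad(s,t\in K)\ .
\end{equation}

If $m=0$, both $\theta$ and $\theta'$ annihilate $K$, and $\ip{s}{U_bt}=0$
reduces to $AH(s,t)=0$. Then $A=0$ by i), $\theta=0$ by (\ref{ein}) and
$\theta'=0$ by (\ref{sym}), so $U_b=0$. We assume henceforth that $m>0$.

For a unit spinor $s\in K_\pm(v)$ we have $|\omega s|^2+|\tau s|^2=m^2$, and
$\ip{s}{U_vs}=0$ becomes
\begin{equation}\label{Avv}
 A(v,v)=4m^2+12\,|\omega s|^2\ .
\end{equation}
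This has the following consequence. Let $t\in K_+(v)$ be a unit spinor, and
suppose that $f(t,y)=0$ for two independent $y\in S_+(v)$ orthogonal to $t$. By
(\ref{block}), $\omega t$ lies in the span of $t$ and $y$ for each of them. It is
then proportional to $t$, hence zero. Eqs.~(\ref{Avv}) and (\ref{fs}) give in
that case
\begin{equation}\label{star}
 \omega K_\pm(v)=0\ ,\qquad f(t,t)=wv-3\omega\ ,\qquad wt=\theta t\ ,\qquad |w|=m\ .
\end{equation}

\smallskip
{\it Step 2: no unit spinor $t\in K$ satisfies}
\begin{equation}\label{bad}
 f(t,y)=0\qquad\text{for all }y\in K\ ,\ y\perp t\ .
\end{equation}
Suppose that one does, and let $v=H(t,t)$. Then (\ref{star}) holds, by
(\ref{three}). By (\ref{cyc}) the antisymmetric matrix
\begin{equation}
 G=-\tilde f(t,t)=(v+3)\omega+\Delta\ ,\qquad \Delta=\tau-wv\ ,
\end{equation}
annihilates $K$. Its rank is even, so it is at most four. Its diagonal blocks on
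$S_+(v)$ and $S_-(v)$ are $4\omega$ and $2\omega$, and $\Delta$ is its
off-diagonal part. Choose a unit spinor $y\in K_-(v)$ orthogonal to $wt$. Both
$\omega$ and $\Delta$ annihilate $t$ and $y$.

The vectors $b\perp v$ with $\Delta bt=\Delta by=0$ form a space of dimension at
least four. If $\omega=0$ this is clear, since each of the two blocks of
$G=\Delta$ has rank at most two. If $\omega\neq0$, then $\rank\omega\geq8$ by
ii), so both diagonal blocks of $G$ have rank exactly four. The kernel of $G$ on
$S_\pm(v)$ has dimension at least four and lies in that of $\omega$, so the two
kernels coincide, and $\Delta$ annihilates $\ker\omega$. By ii), $\omega$
involves only four directions of $v^\perp$. Vectors $b$ along the other four
commute with $\omega$, so that $bt,by\in\ker\omega$, as required.

We may thus choose a unit vector $b\perp v$ with
\begin{equation}
 \Delta bt=\Delta by=0\ ,\qquad b\cdot w=0\ ,\qquad \ip{bt}{y}=0\ .
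\end{equation}
Define $\hat b\perp v$ by $\hat bt=wby$. Then $\hat b\cdot w=m^2\ip{y}{bt}=0$
and $\hat b\cdot b=-\ip{y}{wt}=0$, so $\hat b$, $w$, $b$ anticommute. We now
evaluate $\hat b\cdot M(t,y)b$ using $\theta=v\omega+\Delta+wv$. The term
$v\omega$ does not contribute, because $t\in S_+(v)$ and $y\in S_-(v)$. The term
$\Delta$ does not contribute either, because it annihilates $t,y,bt,by$. The
term $wv$ contributes $-4wbv$ to $\Omega_b$. Therefore
\begin{equation}
 2\,\hat b\cdot M(t,y)b=4\ip{\hat bt}{wby}-4\ip{\hat by}{wbt}
 =8\ip{\hat bt}{wby}=8m^2\neq0\ ,
\end{equation}
which contradicts (\ref{bad}).

\smallskip
{\it Step 3: $\theta$ preserves $K$}. For $s\in K$ write
$\theta s=\alpha s+\beta s$, with $\alpha s\in K$ and $\beta s\in K^\perp$. By
(\ref{m}), $\beta^T\beta=m^2+\alpha^2$. Hence
$K_0=\ker\beta=\ker(m^2+\alpha^2)$ is $\theta$-invariant, and $J=\theta/m$ is a
complex structure on it. Let $K_1$ be its orthogonal complement in $K$, and
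suppose that $r=\dim K_1>0$. As $\beta$ is injective on $K_1$, we have
$r\leq n$. The number $\dim K_0=16-n-r\geq6$ is even.

By (\ref{sym}) and the last of eqs.~(\ref{m}), every $\tilde f(s,t)$ with
$s,t\in K$ commutes with $\alpha$ on $K$. It therefore preserves $K_0$ and $K_1$
and commutes with $J$ on $K_0$. We claim that
\begin{equation}\label{kill}
 \tilde f(t,y)K_0=0\qquad(t\in K_1\ ,\ y\in K)\ .
\end{equation}
For $y\in K_1$ this is the $K_0$ component of (\ref{cyc}) with $s\in K_0$. For
$y\in K_0$, the $K_0$ component of (\ref{cyc}) shows that
$T(y,s,\hat s)=\ip{\hat s}{\tilde f(t,y)s}$ is a three-form on $K_0$. Moving $J$
from its second argument to its third changes the sign. By antisymmetry the same
holds for any two arguments, and moving $J$ around all three gives $T=-T$. This
proves (\ref{kill}).

By Step 2 there is a nonzero two-form $\rho=f(t,y)$ with $t\in K_1$, $y\in K$,
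$y\perp t$. It commutes with $\theta$, preserves $K$ and annihilates $K_0$. Let
$Z$ be its kernel in $K_1$; then $\dim Z\equiv r \pmod 2$. Since $\rho$ commutes
with $\beta$, it annihilates $K_0\oplus Z\oplus\beta Z$, and ii) gives
\begin{equation}
 16-n-r+2\dim Z\leq8\ .
\end{equation}
The numbers $n$, $r$ and $\dim Z$ have the same parity, and $r\leq n\leq5$. This
leaves only $(n,r,\dim Z)=(4,4,0)$ and $(5,5,1)$. In both cases equality holds,
so $\rho\propto\gamma_1\gamma_2+\gamma_3\gamma_4$ in a suitable basis.

Put $\Pi=\gamma_1\gamma_2\gamma_3\gamma_4$. As $\rho^2\propto\Pi-1$, the
involution $\Pi$ commutes with $\theta$ and preserves $K$, and (\ref{f}) gives
$\Pi f(s,t)\Pi=f(\Pi s,\Pi t)$. Let $S^{\rm e}=\ker\rho$ and $S^{\rm o}$ be its
$+1$ and $-1$ eigenspaces. Then $K=K^{\rm e}\oplus K^{\rm o}$, where
$K^{\rm e}=K_0\oplus Z$ has codimension at most one in $S^{\rm e}$ and
$K^{\rm o}\subset K_1$ is four-dimensional. We show that any unit spinor
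$t\in K^{\rm o}$ satisfies (\ref{bad}).

If $y\in K^{\rm e}$, then $f(t,y)$ interchanges $S^{\rm e}$ and $S^{\rm o}$. It
annihilates $K_0$, so its rank is at most four, and it vanishes by ii). Next,
$v=H(t,t)$ lies in the span $\R^5$ of $e_5,\dots,e_9$. The spaces
$S^{\rm e}\cap S_\pm(v)$ are four-dimensional and meet $K^{\rm e}$ in at least
three dimensions, so (\ref{star}) applies. The antisymmetric matrix $\omega$
preserves both spaces and has a kernel of dimension at least three in each, so
it annihilates $S^{\rm e}$. It annihilates $t$ as well, and hence $\omega=0$ by
ii). Thus $f(t,t)=wv$, and $w\in\R^5$ because $f(t,t)$ commutes with $\Pi$. This
holds for all unit $t\in K^{\rm o}$, so $f(t,y)\in\Lambda^2\R^5$ for all
$t,y\in K^{\rm o}$. Such a two-form commutes with $\gamma_1$. If $y\perp t$, it
annihilates $K_0\oplus\gamma_1K_0$, of dimension at least $12$, and so it
vanishes. Thus (\ref{bad}) holds, contrary to Step 2. We conclude that $K_1=0$.

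\smallskip
{\it Step 4: $\theta'=0$ and $\theta$ is decomposable}. Now $J=\theta/m$ is a
complex structure on all of $K$. Thus $n\leq4$, and $\theta'K=0$ by (\ref{m}).
Writing $A=m^2(10+6L)$, the equation $\ip{s}{U_bt}=0$ becomes
\begin{equation}\label{L}
 LH(s,t)=H(Js,Jt)\qquad(s,t\in K)\ .
\end{equation}
Hence $L^2=1$, and $\R^9=V_+\oplus V_-$, with $L=\pm1$ on $V_\pm$. The matrix
$A$ equals $16m^2$ on $V_+$ and $4m^2$ on $V_-$.

We check first that $V_-\neq0$. Otherwise $H(s,Jy)=-H(Js,y)$ on $K$, and $J$
preserves every $K_+(v)$. Choose $v$ such that $-v$ is not the Hopf image of a
unit spinor in $K^\perp$; this is possible because $\dim K^\perp\leq4$. Then
$K^\perp\cap S_-(v)=0$, so $K$ projects onto $S_-(v)$. Take orthonormal spinors
$s_1$, $s_2=Js_1$, $s_3$, $s_4=Js_3$ in $K_+(v)$. By (\ref{tri}),
$-(Jy)_-=\sigma_1^T\sigma_2y_-=\sigma_3^T\sigma_4y_-$ for all $y\in K$, so that
$\sigma_1^T\sigma_2=\sigma_3^T\sigma_4$. This is impossible: for a fifth
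orthonormal spinor $s_5\in S_+(v)$, the invertible matrix $\sigma_1^T\sigma_5$
anticommutes with the left side and commutes with the right side.

Let now $v\in V_-$ and $s\in K_+(v)$ have unit length. By (\ref{Avv}),
$\omega K_\pm(v)=0$. Thus $mJs=ws\in K_-(v)$ and $\tau Js=-ms=-wJs$. We apply
(\ref{fs}) to $s$, and then to $Js$, for which $(v,\omega,w)$ is replaced by
$(-v,-\omega,-w)$:
\begin{equation}
 f(s,s)=wv-3\omega\ ,\qquad f(Js,Js)=wv+3\omega\ .
\end{equation}
By (\ref{sym}) the difference $6\omega$ preserves $K$. On the other hand, for
$t,y\in K$,
\begin{equation}
 2\ip{t}{\omega y}=m\,v\cdot\big[H(t,Jy)-H(Jt,y)\big]
 =m\,v\cdot(1+L)H(t,Jy)=0\ .
\end{equation}
Hence $\omega K=0$, and $\omega=0$ by ii). So $\theta$ anticommutes with every
vector of $V_-$, {\it i.e.} $\theta\in\Lambda^3V_+$. Moreover $w=mH(s,Js)$ lies
in $V_-$ by (\ref{L}), and (\ref{sym}) gives $\theta'=[wv,\theta]=0$.

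It remains to find the spectrum of $\theta$. Let $s\in K\otimes\C$ satisfy
$\theta s=ims$. For $b\in V_-$ we have $\theta bs=-im\,bs$, while for
$b\in V_+$
\begin{equation}
 0=U_bs=\big[(3\theta+im)^2+16m^2\big]bs
  =9\,(\theta-im)\big(\theta+\tfrac53im\big)bs\ .
\end{equation}
By i), the spinors $bs$ and their conjugates span $S\otimes\C$. Thus $\theta^2$
can only have the eigenvalues $-m^2$ and $-\frac{25}9m^2$. The multiplicity $j$
of the second is even, and $j\leq n\leq4$. With $p=\dim V_+$, eq.~(\ref{ein})
reads $36+12p=72+8j$, or
\begin{equation}\label{arith}
 3p=9+2j\ .
\end{equation}
Therefore $j=0$ and $p=3$. In a basis adapted to $V_+$ we have
$\theta=\pm m\gamma_1\gamma_2\gamma_3$, and (\ref{U}) gives $U_b=0$ for
$b\in V_+$ and for $b\in V_-$.

Plane waves with $n\leq5$ are thus maximally supersymmetric. By Sec.~2, every
solution with $n\leq5$ has ${\cal R}=0$.

\medskip
5. {\it Quotients and the six-preon solution}. A solution with ${\cal R}=0$ is
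locally isomorphic to Minkowski space, $AdS_4\times S^7$, $AdS_7\times S^4$ or
the Kowalski-Glikman wave, which is the wave found in Step 4 \cite{FP}. As in
\cite{FG,GGP}, its fundamental group acts on the $32$ Killing spinors of the
simply connected model through spin lifts of isometries that preserve $F$, the
orientation and the time orientation. The Killing spinors of $M$ are the
invariant ones. To complete the proof of (\ref{main}), we show that such a
transformation $W$ with $\rank(W-1)\leq5$ is the identity.

In Minkowski space $W\in Spin(1,10)$. The currents of any space of more than
$16$ spinors span all vectors \cite{FH}. Hence $W$ fixes all vectors, so
$W=\pm1$, and the sign must be $+$.

In the two $AdS$ cases the complexified Killing spinors form $\C^4\otimes\C^8$,
and $W=W_1\otimes W_2$ with $W_1\in Sp(4,\C)$ and $W_2\in SO(8,\C)$. If $W_1$ is
not a scalar, choose $z\in\C^4$ that is not an eigenvector. Then $W-1$ is
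injective on $z\otimes\C^8$, and its rank is at least $8$. If $W_1$ is a scalar
we may take $W_1=1$. Then $\rank(W-1)=4\rank(W_2-1)$, which is at least $8$
unless $W_2=1$, because an orthogonal matrix with $\rank(W_2-1)=1$ is a
reflection.

For the wave, $\theta=mI$ with $I=\gamma_1\gamma_2\gamma_3$, and we use $I$ to
identify $S$ with $\C^8$. The relevant isometries are generated by translations
in $u$, by $SO(3)\times SO(6)$ and by a Heisenberg group \cite{FP0}. On the
values $(\chi,\eta_0)$ at $u=0$, the first two act as
$(e^{i\varphi}h,\,e^{-3i\varphi}h)$ with $h\in SU(8)$. The Heisenberg element
associated with a solution of $b''+Ab=0$ fixes $\chi$ and adds
$(b'-\Omega_b)\chi$ to $\eta_0$; this has the form $(b_1+Ib_2)\chi$ with
$b_1,b_2\in\R^9$. Thus $W$ is block triangular, and $\rank(W-1)$ is at least the
sum of the ranks of its diagonal blocks. If it is at most $5$, then
$e^{i\varphi}h$ and $e^{-3i\varphi}h$ have a common nonzero fixed vector, so
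$e^{4i\varphi}=1$. The two blocks are then equal to a single $h_1\in SU(8)$.
The complex rank of $h_1-1$ is at most one, which forces $h_1=1$. Finally,
$b_1+Ib_2$ has rank at least $8$ unless $b_1=b_2=0$. Indeed, a nonzero kernel
requires $|b_1|=|b_2|$, and it is then the $-1$ eigenspace of the traceless
orthogonal matrix $b_1Ib_2/|b_1|^2$. Hence $W=1$, and (\ref{main}) is proved.

The bound cannot be improved. The next solution of (\ref{arith}) with even $j$
is $j=6$, $p=7$, and it is realized by the wave of \cite{Mi}, as we now verify.
Let $I_0=\gamma_8\gamma_9$. One may write $S=\R^8\otimes\R^2$, with $I_0$ acting
on the second factor, in such a way that the three-forms on $\R^7$ are the
matrices $I_0N$ with $N$ symmetric and traceless on $\R^8$. Take the constant
profiles
\begin{equation}
 \theta=mI_0N\ ,\qquad
 N={\rm diag}\big(1,1,1,1,1,-\tfrac53,-\tfrac53,-\tfrac53\big)\ ,\qquad
 A=m^2\,{\rm diag}(16,\dots,16,4,4)\ .
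\end{equation}
Both sides of (\ref{ein}) equal $120m^2$. The space $\ker(N-1)\subset S$ is
ten-dimensional and $\theta$-invariant. On it
$U_bs=m^2[16-(3N+1)^2]bs=0$ for $b\in\R^7$, while $U_b=4m^2b(1-N^2)$ for
$b\perp\R^7$. Thus $K=\ker(N-1)$, $k=26$ and $n=6$.

The same gap holds locally in massless type IIA supergravity. A solution with
$27$ or more Killing spinors lifts to a $D$=11 solution with ${\cal R}=0$. The
flow along the eleventh direction has $\rank(W-1)\leq5$, so it fixes all $32$
Killing spinors, and all of them descend to $D$=10. The value $26$ is attained
by a reduction of the wave above \cite{Mi}.

Summarizing, the M-algebra admits composites of one to five BPS preons, but none
of them is a classical solution of $D$=11 supergravity, whereas a composite of
six is. Our argument uses the uncorrected connection (\ref{D}) and field
equations, and it leaves open whether higher-derivative corrections can lower
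this number \cite{BA2}.

\end{document}
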